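\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\newcommand{\E}{\mathbb E}
\newcommand{\p}{\mathbb P}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cL}{\mathcal L}
\newcommand{\cE}{\mathcal E}
\newcommand{\mg}{\mathcal M_G}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\tmix}{t_{\rm mix}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}{Definition}[section]

\title{Bounding the Lifetime of Ising Droplets using Exponential Weights}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Droplets of one phase surrounded by another govern how spin systems relax at low
temperature. The Lifshitz law predicts that under Glauber dynamics a droplet of side
$L$ survives for a time of order $L^2$. We prove the lower bound in this law for the
Ising model in every dimension $d\geq2$ and at every positive temperature below the
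critical one. In particular, the mixing time on a cube is $\Omega(L^2)$ for every
boundary condition. At zero temperature we obtain $\Omega(L^2/\log L)$, which together
with an upper bound of Lacoin determines the exponent in dimensions $d\geq4$. The
proofs use an exponential weight, built from a multiscale notion of volume that ignores
thermal noise. We also prove lower bounds for two related predictions. The spin
autocorrelation in the planar plus phase is at least $e^{-C\sqrt t}$, as conjectured
by Huse and Fisher, and the excess free energy after a quench cannot decay with an
exponent larger than $1/2$.
\end{abstract}

\section{Introduction}

This paper is about how long a local Markov chain needs to replace one phase of a spin
system by another. The question comes up in physics, where it determines how a magnet
or an alloy orders after it is cooled. It also comes up in sampling, where the wrong
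phase is the natural worst starting state. The standard example is the Ising model on
a cube of side $L$ in $\Z^d$, with plus spins on the boundary and minus spins inside.
Glauber dynamics updates each spin at rate one, and below the critical temperature the
minus droplet shrinks slowly from its edge.

Lifshitz \cite{Lif} and Allen and Cahn \cite{AC} argued that the edge moves at a speed
proportional to its mean curvature. The lifetime of the droplet, and the mixing time
of the chain, should then have order $L^2$. This is the \emph{Lifshitz law}. The same
picture predicts that after a quench from infinite temperature the excess free energy
per site decays like $t^{-1/2}$. Huse and Fisher \cite{HF} used it to predict that in
the planar plus phase, rare large droplets make the spin autocorrelation decay like
$e^{-c\sqrt t}$.

The law is best understood at zero temperature, where the corners of the droplet
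evolve as monotonic surfaces. In two dimensions the lifetime has order $L^2$
\cite{FSS,CMST}, and the limiting shape is known \cite{LST}. In three dimensions,
Caputo et al.\ \cite{CMST} used lozenge tilings to place the lifetime between
$cL^2/\log L$ and $L^2(\log L)^C$; see \cite{AT} for recent work on the tiling chain.
Lacoin \cite{Lac} extended the upper bound to all $d\geq4$. There the surfaces are not
exactly solvable, and a matching lower bound was left open.

At positive temperature most work has concerned upper bounds in the plane. These were
improved in \cite{M94,MT} and reached $L^{O(\log L)}$ in \cite{LMST}. A polynomial
bound has been reported recently \cite{Poly}; we know that work only by its title and
do not use it. Gheissari and Sly \cite{GS} proved rapid ordering from biased random
starting states. The closest work on lower bounds is by Bodineau and Martinelli
\cite{BM}. Following a suggestion of Yau, they built a test function that detects a
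large droplet. They showed that, up to logarithmic corrections, the logarithmic Sobolev
constant is at least $L^2$ and the planar relaxation time is at least $L$. They also
bounded from below, by $e^{-\sqrt t}$ with logarithmic corrections, the probability
that two coupled copies of the planar dynamics disagree at the origin. A bound on the
logarithmic Sobolev constant does not by itself bound the total variation mixing time
from below. For that mixing time, with plus boundary and a fixed positive temperature
below the critical one, we know of no earlier lower bound beyond order $L$.

\subsection{Our results}

We prove the lower bound in the Lifshitz law for all $d\geq2$ and all
$\beta_c<\beta<\infty$, with no logarithmic correction. The magnetization of the cube
stays close to that of the minus phase for a time of order $L^2$, whatever the boundary
condition (Theorem~\ref{main}). The mixing time is therefore $\Omega(L^2)$, and the
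planar relaxation time is $\Omega(L)$. For plus boundary these are the conjectured
orders. At zero temperature we prove the bound $\Omega(L^2/\log L)$ in every dimension
(Theorem~\ref{zero}), so by \cite{Lac} the lifetime is $L^{2+o(1)}$ for $d\geq4$.

We then turn to infinite volume. We prove the lower bound $e^{-C\sqrt t}$ of Huse and
Fisher for the autocorrelation itself (Theorem~\ref{auto}). We also show that the
excess free energy $h(t)$ after a quench satisfies
$\int_1^\infty h(t)t^{-1/2}dt=\infty$ (Theorem~\ref{quench}). We do not prove any of
the matching upper bounds.

Our method resembles the exponential metric of Greenberg, Randall and Streib
\cite{GRS}. For monotonic surfaces with bias $\lambda$, they weight discrepancies by
powers of $\sqrt\lambda$. In the plane, opposing moves then cancel to first order.
What remains has order $\chi^2$, where $\chi=\sqrt\lambda-1$, and this sets the time
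scale $\chi^{-2}$. They use the cancellation to show that a chain is fast, and we use
a similar one to show that a chain is slow. Our chain has no bias, so we introduce $\lambda$ as a
free parameter and weight a configuration by $\sqrt\lambda$ raised to the volume of
its plus phase. Taking $\chi$ of order $1/L$ gives the time scale $L^2$.

In our setting the cancellation comes from time reversal, by an argument of Lyons and
Zheng \cite{LZ}. Exponential weights are used similarly in the heat kernel bounds of
Davies \cite{Dav}. The main new ingredient is the definition of the volume. It changes
by a bounded amount in each move, and the number of moves that can change it has an
exponential moment that is bounded uniformly in $L$.

Section~\ref{model} defines the chain and records what we need about equilibrium.
Section~\ref{expsec} proves the exponential inequality. Section~\ref{slow} applies it
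on a cube, first at zero temperature and then in general. Section~\ref{infinite}
treats infinite volume, and the last section lists open questions.

\section{The Markov chain}\label{model}

Fix $d\geq2$ and let $\Lambda=\{1,\dots,L\}^d$. Distances are measured in the sup
norm, and $B(x,r)$ is the ball of radius $r$ about $x$ in $\Z^d$. A \emph{boundary
condition} $\tau$ assigns a value in $\{-1,0,1\}$ to each site outside $\Lambda$. The
Ising measure on $\{\pm1\}^\Lambda$ at inverse temperature $\beta$ is
\[
\pi^\tau(\sigma)\ \propto\ \exp\Big(\beta\sum_{x\sim y}\sigma(x)\sigma(y)\Big),
\]
where the sum is over edges that meet $\Lambda$ and $\sigma=\tau$ outside $\Lambda$.
Let $s_x$ be the sum of the spins adjacent to $x$.

\vspace{.15in}
\noindent{\bf The Glauber chain $\mg$}

\vspace{.05in}
\noindent{\tt Give every site an independent Poisson clock of rate 1.}
\begin{itemize}
\item {\tt When the clock at $x$ rings, set $\sigma(x)=+1$ with probability
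$1/(1+e^{-2\beta s_x})$.}
\item {\tt With the remaining probability, set $\sigma(x)=-1$.}
\end{itemize}

\noindent We write $\sigma_t$ for the state at time $t$, and $c_x(\sigma)\leq1$ for
the rate of the move from $\sigma$ to the configuration $\sigma^x$ flipped at $x$. The
chain is reversible with respect to $\pi^\tau$. It is also monotone: copies that share
their clocks and random numbers stay ordered. The mixing time $\tmix$ is the first
time at which the total variation distance to $\pi^\tau$ is at most $1/4$ from every
start. One unit of time corresponds to $L^d$ steps of the discrete chain. At
$\beta=\infty$ an updated spin takes the sign of $s_x$, with ties broken by a fair
coin.

For $\beta>\beta_c$, let $\mu^+$ and $\mu^-$ be the plus and minus phases on $\Z^d$,
and let $m^*>0$ be the mean spin under $\mu^+$. Both are reversible for $\mg$ run on
all of $\Z^d$. Both are ergodic under translations, so the magnetization
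$M(\sigma)=L^{-d}\sum_{x\in\Lambda}\sigma(x)$ tends to $\pm m^*$ in
$\mu^\pm$-probability.

Exactly $2dL^{d-1}$ edges leave $\Lambda$, and the marginals of $\mu^\pm$ on $\Lambda$
are mixtures of measures $\pi^\tau$. So if each of $\nu,\nu'$ is one of these marginals
or one of the $\pi^\tau$, then
\begin{equation}\label{surface}
\nu(\sigma)\leq e^{\kappa L^{d-1}}\nu'(\sigma)\quad\text{for all }\sigma,
\qquad\text{where }\kappa=8d\beta.
\end{equation}

We need one deep fact about equilibrium, the coarse graining theorem of Pisztora
\cite{Pis}. For $d\geq3$, Bodineau \cite{B05,B06} showed that its hypotheses hold for
all $\beta>\beta_c$. For $d=2$, see Couronn\'e and Messikh \cite{CM}.

\begin{theorem}[\cite{Pis,B05,B06,CM}]\label{pisztora}
Let $\beta_c<\beta<\infty$, $0<m<m^*$ and $r>0$, and let $K$ be large enough. Consider
the random-cluster measure on $B(0,2K)$ with $q=2$, $p=1-e^{-2\beta}$ and any boundary
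condition. With probability at least $1-K^{-r}$, one open component contains at least
$m|B(0,K)|$ sites of $B(0,K)$, and every other component that meets $B(0,K)$ has
diameter at most $\sqrt K$.
\end{theorem}

We use it only through the following standard consequence.

\begin{lemma}\label{peierls}
Let $\beta_c<\beta<\infty$, $0<m<m^*$ and $r>0$, and let $K$ be large enough. Suppose
$x_1,\dots,x_k$ have pairwise distances greater than $4K$. Then the
$\mu^\pm$-probability that the average spin in $B(x_i,K)$ lies in $(-m,m)$ for every
$i$ is at most $K^{-rk}$.
\end{lemma}

\begin{proof}
We can sample $\mu^\pm$ from the wired random-cluster measure by giving infinite
clusters the sign $\pm$ and finite clusters independent fair signs \cite{Gri}. Fix
$m'\in(m,m^*)$. Call $i$ \emph{regular} if the event of Theorem~\ref{pisztora} holds
around $x_i$, with parameters $m'$ and $r+1$. The balls $B(x_i,2K)$ are disjoint. By
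the domain Markov property, any $n$ given indices are all irregular with probability
at most $K^{-(r+1)n}$.

Now condition on the edges, and let $i$ be regular. The small components that meet
$B=B(x_i,K)$ are entire clusters, each with at most $(\sqrt K+1)^d$ sites. For the
average to lie in $(-m,m)$, their total spin in $B$ must exceed $(m'-m)|B|$ in
absolute value. By Hoeffding's inequality this has probability at most
\[
2\exp\Big(-\frac{(m'-m)^2|B|}{2(\sqrt K+1)^d}\Big)\leq K^{-r-1},
\]
independently for different regular $i$. Summing over the set of irregular indices
gives the bound $(2K^{-r-1})^k\leq K^{-rk}$.
\end{proof}

\section{Time reversal with exponential weights}\label{expsec}

We measure the progress of the chain by a function $F$ that depends on finitely many
spins. Let
\[
\nabla_xF(\sigma)=F(\sigma^x)-F(\sigma),\qquad
\Gamma_F(\sigma)=\sum_xc_x(\sigma)\,(\nabla_xF(\sigma))^2 .
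\]
The drift of $F$ is $\cL F=\sum_xc_x\nabla_xF$. When $F$ is the volume of a droplet,
the drift is a sum of about $L^{d-1}$ terms of both signs. The Lifshitz law says that
they cancel down to order $L^{d-2}$, which is hard to see one configuration at a time.
The following inequality avoids estimating the drift. It is a form, for jump processes,
of the forward and backward martingale argument of \cite{LZ}.

\begin{theorem}\label{expthm}
Run $\mg$ in equilibrium, with stationary measure $\pi=\pi^\tau$ or $\pi=\mu^+$.
Suppose $|\nabla_xF|\leq b$ for all $x$, and let $\lambda=e^\theta$ with
$0<\theta\leq1/b$. Then for all $t>0$,
\[
\E\Big[\big(\sqrt\lambda\,\big)^{F(\sigma_t)-F(\sigma_0)}\Big]
\leq\pi\big(e^{\theta^2t\,\Gamma_F}\big)^{1/2}.
\]
\end{theorem}

\begin{proof}
Put
\[
\Delta=F(\sigma_t)-F(\sigma_0),\qquad I=\int_0^t\cL F(\sigma_u)\,du,\qquad
Q=\theta^2\int_0^t\Gamma_F(\sigma_u)\,du .
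\]
For real $s$, the exponential martingale of $sF$ gives
\[
\E\exp\Big(s\Delta-\int_0^t\sum_xc_x(\sigma_u)
\big(e^{s\nabla_xF(\sigma_u)}-1\big)\,du\Big)=1 .
\]
Take $s=\pm\theta$ and use $e^z-1\leq z+z^2$ for $|z|\leq1$. This yields
\[
\E\,e^{\theta(\Delta-I)-Q}\leq1\qquad\text{and}\qquad
\E\,e^{\theta(-\Delta+I)-Q}\leq1 .
\]
Reversing time preserves the law of the path. It fixes $I$ and $Q$ and changes the
sign of $\Delta$. So the second inequality also says
$\E\,e^{\theta(\Delta+I)-Q}\leq1$. The drift now cancels in the identity
\[
e^{\theta\Delta/2}=\big(e^{\theta(\Delta-I)-Q}\big)^{1/4}
\big(e^{\theta(\Delta+I)-Q}\big)^{1/4}\big(e^Q\big)^{1/2},
\]
and H\"older's inequality gives $\E\,e^{\theta\Delta/2}\leq(\E\,e^Q)^{1/2}$. Finally,
by Jensen's inequality and stationarity,
\[
\E\,e^Q\leq\frac1t\int_0^t\E\,e^{\theta^2t\,\Gamma_F(\sigma_u)}\,du
=\pi\big(e^{\theta^2t\,\Gamma_F}\big).\qedhere
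\]
\end{proof}

To see what is required of $F$, suppose that it changes by order $L^d$ when one phase
replaces the other. By \eqref{surface}, starting in the wrong phase costs a factor
$e^{\kappa L^{d-1}}$. The weight $e^{\theta\Delta/2}$ overcomes this cost once
$\theta$ is a large multiple of $1/L$. If $F$ is the number of plus spins, then thermal
flips in the bulk make $\Gamma_F$ of order $L^d$, and the theorem is useful only up to
time $L$. To reach time $L^2$ we need a volume that responds only to flips near a large
interface.

\section{Slow mixing of the Glauber chain}\label{slow}

Our main result is the following.

\begin{theorem}\label{main}
Let $d\geq2$ and $\beta_c<\beta<\infty$.
\begin{enumerate}
\item For every $\varepsilon>0$ there is $c>0$ such that, if $\mg$ starts from the all
minus configuration or from the marginal of $\mu^-$, then uniformly in $\tau$,
\[
\p\big[M(\sigma_t)\leq-m^*+\varepsilon\text{ for all }t\leq cL^2\big]\to1
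\qquad\text{as }L\to\infty.
\]
\item Uniformly in $\tau$, we have $\tmix=\Omega(L^2)$. If $d=2$, the spectral gap is
$O(1/L)$.
\end{enumerate}
\end{theorem}

At zero temperature with plus boundary, the all plus configuration is absorbing. Let
$T_+$ be the time to reach it from the all minus configuration.

\begin{theorem}\label{zero}
Let $d\geq2$ and $\beta=\infty$. Then
$\p\big[T_+>L^2/(200\,d^3\ln L)\big]\to1$ as $L\to\infty$.
\end{theorem}

\noindent Lacoin \cite{Lac} proved that for $d\geq4$ there is $C$ with
$\p[T_+\leq L^2(\ln L)^C]\to1$. Hence $\ln T_+/\ln L\to2$ in probability in these
dimensions.

We begin with zero temperature, where there is no thermal noise and the ordinary
volume is good enough.

\subsection{Zero temperature}

\begin{proof}[Proof of Theorem~\ref{zero}]
The chain at $\beta=\infty$ is not reversible, so we compare it with the chain at
$\beta=d\ln L$. Since $s_x$ is even, their update probabilities differ by at most
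$e^{-4\beta}$. They can therefore be coupled to agree until time $L^2$, except with
probability at most $L^{d+2}e^{-4\beta}\to0$. It suffices to show that the second
chain is unlikely to be all plus at time $t=L^2/(200d^2\beta)$.

Let $D(\sigma)$ be the number of edges whose endpoints disagree, so that the stationary
measure is $\pi(\sigma)=e^{-2\beta D(\sigma)}/Z$. A configuration is determined by its
disagreeing edges, and at most $2dL^d$ edges meet $\Lambda$. Therefore
\[
\sum_\sigma e^{-\beta D(\sigma)}\leq(1+e^{-\beta})^{2dL^d}\leq e^{2d}.
\]
It follows that $1\leq Z\leq e^{2d}$ and $\pi(e^{\beta D})\leq e^{2d}$. It also follows
that the all minus configuration has probability at least $e^{-4d\beta L^{d-1}-2d}$.

Let $F$ be the number of plus spins, so $b=1$. A site on no disagreeing edge flips at
rate at most $e^{-4d\beta}$, and hence $\Gamma_F\leq2D+1$. Take $\theta=10d\beta/L$,
which is at most $1$ for large $L$. Then $\theta^2t=\beta/2$, and the right side of
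Theorem~\ref{expthm} is at most $e^{\beta/4+d}$. On the left side we keep only the
paths from all minus to all plus. Their weight is
$e^{\theta L^d/2}=e^{5d\beta L^{d-1}}$, so
\[
\p[\sigma_t\equiv+1\mid\sigma_0\equiv-1]
\leq\exp\big(-d\beta L^{d-1}+\beta/4+3d\big)\to0.\qedhere
\]
\end{proof}

\subsection{A volume that ignores thermal noise}\label{volume}

At positive temperature a cube contains bubbles of the opposite phase whose size grows
with $L$. We could hide them by averaging over blocks of logarithmic size, much as in
\cite{BM}. However, this thickens the interface and loses a power of $\log L$. Instead
we average over a sequence of scales. After each average we amplify the result
slightly and truncate it. The truncations erase the bubbles one scale at a time, while
the amplifications have a bounded product.

Fix $\beta_c<\beta<\infty$ and $0<m<m^*$. Let $K\geq\max(20d,2/m)$ be a large integer,
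depending only on $d$, $\beta$ and $m$. Set
\[
r_j=K^{j^2}\ \ (j\geq1),\qquad m_1=m,\qquad m_j=1-K^{-j}\ \ (j\geq2),\qquad b=4/m .
\]

\begin{definition}
Let $u_0=\sigma$. For $j\geq1$, let $a_j(x)$ be the average of $u_{j-1}$ over
$B(x,r_j)$, and let
\[
u_j(x)=\max\big\{-1,\ \min\{1,\ a_j(x)/m_j\}\big\}.
\]
The site $x$ is {\em $j$-decided} if $|a_j(x)|\geq m_j+K^{-j}/2$, and
{\em $j$-undecided} otherwise.
\end{definition}

\noindent Thus $u_j(x)$ is an odd function of the spins within distance
$R_j=r_1+\dots+r_j$ of $x$. It equals $\pm1$ when $x$ is $j$-decided. The next lemma
holds for every configuration.

\begin{lemma}\label{geometry}
Let $j\geq1$.
\begin{enumerate}
\item Flipping one spin changes $u_j$ by at most $b$ in the $\ell^1(\Z^d)$ norm, and
does not change $u_j$ at any $j$-decided site.
\item Adjacent $j$-decided sites have the same value of $u_j$.
\item If $j\geq2$ and $x$ is $j$-undecided, then no ball of radius $4r_{j-1}$ contains
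all the $(j-1)$-undecided sites of $B(x,r_j)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Neither averaging nor truncation increases $\ell^1$ distances. So a flip changes $u_j$
by at most $2/(m_1\cdots m_j)\leq b$. The same bound holds for $u_{j-1}$, and therefore
$a_j(x)$ changes by at most $b/(2r_j)^d\leq K^{-j}/2$. This proves part 1.

For part 2, the values of $a_j$ at adjacent sites differ by at most
$2/(2r_j+1)<2m_j$. At decided sites they cannot have opposite signs.

For part 3, suppose that $B(z,4r_{j-1})$ contains all of these sites. Let $G$ be the
set of $y\in B(x,r_j)$ such that $|y_i-z_i|>4r_{j-1}$ for every coordinate $i$. Any two
points of $G$ can be joined by a lattice path in $B(x,r_j)$ that corrects one
coordinate at a time. Since $d\geq2$, every point on this path shares a coordinate
with one of its two ends, and so the path avoids $B(z,4r_{j-1})$. By part 2, $u_{j-1}$
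is identically $1$ or identically $-1$ on $G$. The fraction of $B(x,r_j)$ outside $G$
is at most $d(8r_{j-1}+1)/(2r_j+1)\leq5dK^{1-2j}$. Hence
\[
|a_j(x)|\geq1-10dK^{1-2j}\geq1-K^{-j}/2,
\]
and $x$ is $j$-decided.
\end{proof}

Given a finite set $A\subset\Z^d$ and a scale $J\geq1$, call a site \emph{pivotal} if
flipping its spin changes $u_J$ somewhere in $A$. We now show that pivotal sites are
rare. Counting trees of bad sites in this way is a familiar step in renormalization
(see, e.g., \cite{Rath}). Here we count all of the trees together, which gives an
exponential moment.

\begin{lemma}\label{moment}
For every finite $A$ and every $J\geq1$, there is a nonnegative integer valued function
$W$ of the spins within distance $R_J$ of $A$ such that:
\begin{enumerate}
\item there are at most $(11K)^dW$ pivotal sites;
\item at most $(9r_J)^dW$ sites of $A$ are $J$-undecided;
\item $\mu^\pm(e^W)\leq\exp\big(|A|\,e^{-2^{J-1}}\big)$.
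\end{enumerate}
\end{lemma}

\begin{proof}
Let $Y_J$ be the set of $J$-undecided sites of $A$. For $j=J,\dots,2$, let $Y_{j-1}$ be
the set of $(j-1)$-undecided sites within distance $r_j$ of $Y_j$. By a fixed rule,
choose a maximal subset $S_j\subseteq Y_j$ whose pairwise distances exceed $4r_j$. Then
every site of $Y_j$ is within distance $4r_j$ of $S_j$. Let $W=|S_1|$.

Suppose that flipping $y$ changes $u_J(x_J)$, where $x_J\in A$. Tracing the change
down the scales gives sites $x_{J-1},\dots,x_1,x_0=y$ such that
$x_{j-1}\in B(x_j,r_j)$ and each $u_j(x_j)$ changes. By Lemma~\ref{geometry}(1), $x_j$
is $j$-undecided for $j\geq1$, so $x_j\in Y_j$. Thus $y$ is within distance $5K$ of
$S_1$, which proves part 1.

Next let $j\geq2$ and $x\in S_j$. The $(j-1)$-undecided sites of $B(x,r_j)$ lie in
$Y_{j-1}$, so they are covered by the balls of radius $4r_{j-1}$ centered in
$S_{j-1}$. By Lemma~\ref{geometry}(3), at least two of these balls are needed. Their
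centers lie in $B(x,2r_j)$, and the balls $B(x,2r_j)$ with $x\in S_j$ are disjoint. We
conclude that
\begin{equation}\label{tree}
|S_{j-1}|\geq2|S_j|\qquad\text{and}\qquad
S_{j-1}\subseteq\bigcup_{x\in S_j}B(x,5r_j).
\end{equation}
In particular $|Y_J|\leq(9r_J)^d|S_J|\leq(9r_J)^dW$, which is part 2.

For part 3, note that $W=0$ if $S_J$ is empty. Fix a value of $S_J$ with $n\geq1$
points, and a value $W=k$. By \eqref{tree} we need only consider $k\geq n2^{J-1}$. We
count the possible sequences $S_{J-1},\dots,S_1$. For $a>0$ and $V\geq1$, a set with at
most $aV$ elements has at most $V^a(1+1/V)^{aV}\leq(eV)^a$ subsets of size at most $a$.
By \eqref{tree}, this applies to the choice of $S_{j-1}$ given $S_j$, with
$a=k2^{2-j}$ and $V=(11r_j)^d$. Since $\sum_{j\geq2}2^{2-j}=2$ and
$\sum_{j\geq2}j^22^{2-j}=22$, there are at most
\[
\big(e^2\,11^{2d}K^{22d}\big)^k
\]
sequences. Every site of $S_1$ is $1$-undecided. We apply Lemma~\ref{peierls} with
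$(m+m^*)/2$ in place of $m$ and with $r=23d$. For large $K$, it shows that each
sequence has probability at most $K^{-23dk}$. If also $K^d\geq e^511^{2d}$, then our
fixed value of $S_J$ contributes at most
\[
\sum_{k\geq n2^{J-1}}e^k\big(e^2\,11^{2d}K^{-d}\big)^k
\leq\sum_{k\geq n2^{J-1}}e^{-2k}\leq e^{-n2^{J-1}}
\]
to $\mu^\pm(e^W)$. Summing over all $S_J\subseteq A$ gives
$\mu^\pm(e^W)\leq(1+e^{-2^{J-1}})^{|A|}$.
\end{proof}

\subsection{Positive temperature}\label{positive}

We can now combine this construction with Theorem~\ref{expthm}.

\begin{proof}[Proof of Theorem~\ref{main}]
We may assume $\varepsilon<m^*$. Let $\delta=\varepsilon/10$ and $m=m^*-\delta$, and
take $K$ large enough that also $\sum_{j\geq2}K^{-j}\leq\delta$. Let $J$ be the least
integer with $2^{J-1}\geq(d+1)\ln L$. Then $R_J=L^{o(1)}$. Let $A$ be the cube of sites
$x$ with $B(x,R_J)\subseteq\Lambda$, and define
\[
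F(\sigma)=\sum_{x\in A}u_J(x).
\]
Both $F$ and $W$ depend only on the spins in $\Lambda$. Lemmas~\ref{geometry}
and~\ref{moment} give
\begin{equation}\label{Fbounds}
|\nabla_xF|\leq b,\qquad\Gamma_F\leq b^2(11K)^dW,\qquad\mu^\pm(e^W)\leq e^{1/L}.
\end{equation}

First we relate $F$ to the magnetization. By the definition of $u_j$, we have
$a_1\leq-m+1+u_1$, and $|u_j-a_j|\leq K^{-j}$ for $j\geq2$. The averages of $a_j$ and
of $u_{j-1}$ over $A$ differ by $O(r_j/L)$. Adding these estimates shows that, for
large $L$ and every $\sigma$,
\begin{equation}\label{FtoM}
M(\sigma)\leq-m^*+3\delta+\Big(1+\frac{F(\sigma)}{|A|}\Big).
\end{equation}

Next we locate the starting value of $F$. Let $\cE=\{F=-|A|\}$. By \eqref{Fbounds},
$W=0$ with $\mu^-$-probability tending to $1$. In that case all of $A$ is $J$-decided,
so $F=\pm|A|$ by Lemma~\ref{geometry}(2). If $F=|A|$, then \eqref{FtoM} applied to
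$-\sigma$ gives $M>0$, and this event has $\mu^-$-probability tending to $0$. Hence
\begin{equation}\label{start}
\mu^-(\cE)\to1 .
\end{equation}

Now set
\[
\theta=\frac{4\kappa}{\delta L},\qquad c=\frac{\delta^2}{16\kappa^2b^2(11K)^d}.
\]
For large $L$ we have $\theta\leq1/b$, and for $t\leq cL^2$ we have
$\theta^2t\,\Gamma_F\leq W$. By Theorem~\ref{expthm} and Markov's inequality, the
stationary chain satisfies
\begin{equation}\label{tail}
\p_\pi\big[F(\sigma_t)-F(\sigma_0)\geq\delta L^d\big]
\leq e^{-2\kappa L^{d-1}}\,\pi(e^W)^{1/2}\qquad(t\leq cL^2).
\end{equation}
Take $\pi=\pi^\tau$. We use \eqref{surface} twice, once to bound $\pi^\tau(e^W)$ by
$4e^{\kappa L^{d-1}}$ and once to change the starting distribution to the marginal
$\nu$ of $\mu^-$. The result is
\[
\p_\nu\big[F(\sigma_t)-F(\sigma_0)\geq\delta L^d\big]\leq2e^{-\kappa L^{d-1}/2}.
\]
Take a union bound over the $O(L^2)$ multiples of $\delta$ in $[0,cL^2]$. Since
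$L^d\leq2|A|$, it follows from \eqref{FtoM} and \eqref{start} that, with probability
tending to $1$, we have $M(\sigma_t)\leq-m^*+5\delta$ at all of these times. Also with
probability tending to $1$, at most $2\delta L^d$ clocks ring in the interval of length
$\delta$ after each of them. Then $M$ changes by at most $4\delta$ within each
interval. This proves part 1 for the start $\nu$. The all minus start follows by
monotonicity.

For part 2, take $\varepsilon=m^*/2$ and $t=cL^2$. From the marginal of $\mu^-$, we
have $M(\sigma_t)<0$ with probability $1-o(1)$. From the marginal of $\mu^+$, we have
$M(\sigma_t)>0$ with probability $1-o(1)$, by part 1 for $-\tau$. So for one of the two
starts, the distance to $\pi^\tau$ at time $t$ is at least $1/2-o(1)$. This gives
$\tmix\geq cL^2$. By \eqref{surface}, the same distance is at most
$e^{\kappa L^{d-1}-\gamma t}$, where $\gamma$ is the spectral gap. When $d=2$ this
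forces $\gamma=O(1/L)$.
\end{proof}

\section{The Markov chain in infinite volume}\label{infinite}

We now run $\mg$ on all of $\Z^d$ and write $P_t$ for its semigroup. Droplets are no
longer imposed by the boundary. They arise either as rare equilibrium fluctuations or
from a disordered starting state.

\subsection{Slow decay of the autocorrelation}

The autocorrelation in the plus phase is
$\rho(t)=\E_{\mu^+}[\sigma_0(0)\sigma_t(0)]-(m^*)^2$. In the plane, a droplet of side
$L$ has probability $e^{-O(L)}$, and we have shown that it survives for a time of order
$L^2$. This is enough to make the lower bound of Huse and Fisher \cite{HF} rigorous.

\begin{theorem}\label{auto}
Let $d=2$ and $\beta_c<\beta<\infty$. There is $C$ such that
$\rho(t)\geq e^{-C\sqrt t}$ for all $t\geq1$.
\end{theorem}

\begin{proof}
Use the notation of Section~\ref{positive} with $\varepsilon=m^*/2$. Let $t$ be large
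and let $L=\lceil\sqrt{t/c}\,\rceil$. By \eqref{surface} and \eqref{start}, we have
$\mu^+(\cE)\geq e^{-\kappa L}/2$. Inequality \eqref{tail} also holds for $\pi=\mu^+$,
so
\[
\p_{\mu^+}\big[F(\sigma_t)-F(\sigma_0)\geq\delta L^2\ \big|\ \sigma_0\in\cE\big]
\leq4e^{-\kappa L}.
\]
By \eqref{FtoM}, the mean of $P_tM$ given $\cE$ is therefore negative. Its
unconditional mean is $m^*$, and so
\[
\Var_{\mu^+}(P_tM)\geq\mu^+(\cE)\,(m^*)^2\geq\tfrac12(m^*)^2e^{-\kappa L}.
\]
Let $f_x(\sigma)=\sigma(x)$. By reversibility and translation invariance,
$\Var_{\mu^+}(P_tf_x)=\rho(2t)$ for every $x$. Since $P_tM$ is an average of the
functions $P_tf_x$, we get $\rho(2t)\geq\Var_{\mu^+}(P_tM)$. This proves the theorem
for large $t$. The same identity shows that $\rho$ is nonincreasing, so increasing $C$
covers all $t\geq1$.
\end{proof}

\subsection{Slow coarsening after a quench}

Start from independent fair spins, and let $\mu_t$ be the distribution at time $t$. Let
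$H_\Lambda(t)$ be the relative entropy of the marginal of $\mu_t$ on $\Lambda$ with
respect to that of $\mu^+$. The \emph{excess free energy} is
$h(t)=\lim_{L\to\infty}L^{-d}H_\Lambda(t)$. This limit exists and is finite
\cite[Chapter 15]{Geo}, and Holley \cite{Hol} showed that it is nonincreasing in $t$.
The prediction is that $h(t)$ has order $t^{-1/2}$. We prove an integrated lower bound,
in the spirit of the coarsening bounds of Kohn and Otto \cite{KO} for the
Cahn--Hilliard equation.

\begin{theorem}\label{quench}
Let $d\geq2$ and $\beta_c<\beta<\infty$. Then
$\int_1^\infty h(t)\,t^{-1/2}\,dt=\infty$. In particular, $h(t)$ is not
$O(t^{-\alpha})$ for any $\alpha>1/2$.
\end{theorem}

The idea is that long range order must eventually appear on every scale, and that the
amount of order gained between times $t$ and $2t$ is at most about $\sqrt t\,h(t)$.

\begin{proof}
Use the construction of Section~\ref{volume} with $m=m^*/2$. For $k\geq1$, let
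$t_k=2^k$ and $h_k=h(t_k)+1/t_k$. Suppose that the integral is finite. Since $h$ is
nonincreasing,
\begin{equation}\label{summable}
\sum_k\sqrt{t_k}\,h_k<\infty .
\end{equation}
Let $J_k$ be the least integer with $2^{J_k-1}\geq k$. Then
$e^{-2^{J_k-1}}\leq1/t_k$ and $r_{J_k+1}=t_k^{o(1)}$. For an integer $R\geq1$, define
\[
G_x^J=\Big(\frac1{|B(x,R)|}\sum_{y\in B(x,R)}u_J(y)\Big)^2,\qquad
g_R(J,t)=\mu_t(G_0^J).
\]
Below, $C$ denotes constants that do not depend on $k$ or $R$. We use the entropy
inequality $\nu(X)\leq H(\nu\,|\,\mu)+\ln\mu(e^X)$ twice.

First apply it to $W$, with $A=\Lambda$ and $J=J_k$. Divide by $L^d$ and let
$L\to\infty$. Lemma~\ref{moment} gives
\begin{equation}\label{undecided}
\mu_t(\text{the origin is $J_k$-undecided})\leq(9r_{J_k})^dh_k\qquad(t\geq t_k).
\end{equation}
If every site of $B(y,r_{J+1})$ is $J$-decided, then $u_{J+1}(y)=u_J(y)$ by
Lemma~\ref{geometry}(2). Since $J_{k+1}$ is $J_k$ or $J_k+1$, it follows that
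\begin{equation}\label{scalestep}
|g_R(J_{k+1},t_{k+1})-g_R(J_k,t_{k+1})|
\leq4(3r_{J_k+1})^d(9r_{J_k})^dh_k\leq C\sqrt{t_k}\,h_k .
\end{equation}

Next let $F=\sum_{x\in\Lambda}G_x^{J_k}$, and let $A$ be the set of sites within
distance $R$ of $\Lambda$. A flip changes $F$ by at most $2b$, and only a pivotal flip
changes it at all. With $1/\theta=2b\sqrt{(11K)^dt_k}$ we have $\theta\leq1/(2b)$ and
$\theta^2t_k\Gamma_F\leq W$. Theorem~\ref{expthm} and Lemma~\ref{moment} give
\[
\ln\E_{\mu^+}\,e^{\theta(F(\sigma_{t_k})-F(\sigma_0))/2}\leq|A|/t_k .
\]
Let $\nu$ have the same marginal on $\Lambda$ as $\mu_{t_k}$, and the same conditional
distribution outside $\Lambda$ as $\mu^+$. The path started from $\nu$ has relative
entropy $H_\Lambda(t_k)$ with respect to the path started from $\mu^+$. By the entropy
inequality,
\[
\tfrac\theta2\,\nu(P_{t_k}F-F)\leq H_\Lambda(t_k)+|A|/t_k .
\]
By the Feller property, $P_{t_k}G_0^{J_k}$ is a uniform limit of functions of finitely
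many spins. So $\nu(P_{t_k}G_x^{J_k})$ tends to $g_R(J_k,t_{k+1})$ as the distance from
$x$ to $\Z^d\setminus\Lambda$ grows. Dividing by $L^d$ and letting $L\to\infty$, we
obtain
\begin{equation}\label{timestep}
g_R(J_k,t_{k+1})-g_R(J_k,t_k)\leq C\sqrt{t_k}\,h_k .
\end{equation}

Summing \eqref{scalestep} and \eqref{timestep} shows that for $n>k$,
\[
g_R(J_n,t_n)\leq g_R(J_k,t_k)+C\sum_{i\geq k}\sqrt{t_i}\,h_i .
\]
Let $n\to\infty$. By \eqref{summable} and \eqref{undecided}, the probability that all
of $B(0,R)$ is $J_n$-decided at time $t_n$ tends to $1$. So the left side tends to $1$.
Now let $R\to\infty$. The measure $\mu_{t_k}$ is ergodic under translations, because it
is a factor of the independent initial spins, clocks and random numbers. It is also
symmetric under a global spin flip, so $u_{J_k}(0)$ has mean zero. By the ergodic
theorem, $g_R(J_k,t_k)\to0$. We conclude that
$1\leq C\sum_{i\geq k}\sqrt{t_i}\,h_i$ for every $k$, which contradicts
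\eqref{summable}.
\end{proof}

\section{Conclusions}

We have proved the lower half of the Lifshitz law in all dimensions $d\geq2$ and at all
positive temperatures below the critical one, along with lower bounds for the planar
autocorrelation and for coarsening. The matching upper bounds seem to need different
ideas, since reversibility limits how fast an interface can move but does not force it
to move. At zero temperature we lose a factor of $\log L$, because we approximate the
chain by one with $\beta$ of order $\log L$. We do not know how to remove this factor
for $d\geq3$.

The construction in Section~\ref{volume} uses the Ising model only through
Lemma~\ref{peierls}, and we used monotonicity only to pass to the all minus start. We
therefore expect the method to apply to other systems with a coarse graining of this
kind, such as the Potts model at low temperature and the hard-core model at high
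fugacity.

\begin{thebibliography}{99}\small
\bibitem{AT} A. Aggarwal and F. Toninelli. Mixing times for Glauber dynamics of
lozenge tilings of the hexagon. arXiv:2605.26664, 2026.
\bibitem{AC} S. Allen and J. Cahn. A microscopic theory for antiphase boundary motion
and its application to antiphase domain coarsening. \emph{Acta Metall.} 27, 1979.
\bibitem{B05} T. Bodineau. Slab percolation for the Ising model.
\emph{Probab. Theory Related Fields} 132, 2005.
\bibitem{B06} T. Bodineau. Translation invariant Gibbs states for the Ising model.
\emph{Probab. Theory Related Fields} 135, 2006.
\bibitem{BM} T. Bodineau and F. Martinelli. Some new results on the kinetic Ising
model in a pure phase. \emph{J. Stat. Phys.} 109, 2002.
\bibitem{CMST} P. Caputo, F. Martinelli, F. Simenhaus and F. Toninelli. ``Zero''
temperature stochastic 3D Ising model and dimer covering fluctuations: a first step
towards interface mean curvature motion. \emph{Comm. Pure Appl. Math.} 64, 2011.
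\bibitem{CM} O. Couronn\'e and R. Messikh. Surface order large deviations for 2D
FK-percolation and Potts models. \emph{Stochastic Process. Appl.} 113, 2004.
\bibitem{Dav} E. B. Davies. Large deviations for heat kernels on graphs.
\emph{J. London Math. Soc.} 47, 1993.
\bibitem{FSS} L. Fontes, R. Schonmann and V. Sidoravicius. Stretched exponential
fixation in stochastic Ising models at zero temperature. \emph{Comm. Math. Phys.} 228,
2002.
\bibitem{Geo} H.-O. Georgii. \emph{Gibbs Measures and Phase Transitions}. De Gruyter,
second edition, 2011.
\bibitem{GS} R. Gheissari and A. Sly. Rapid phase ordering of Ising dynamics on
$\Z^2$. arXiv:2605.08052, 2026.
\bibitem{GRS} S. Greenberg, D. Randall and A. P. Streib. Sampling biased monotonic
surfaces using exponential metrics. arXiv:1704.07322, 2017.
\bibitem{Gri} G. Grimmett. \emph{The Random-Cluster Model}. Springer, 2006.
\bibitem{Hol} R. Holley. Free energy in a Markovian model of a lattice spin system.
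\emph{Comm. Math. Phys.} 23, 1971.
\bibitem{HF} D. Huse and D. Fisher. Dynamics of droplet fluctuations in pure and
random Ising systems. \emph{Phys. Rev. B} 35, 1987.
\bibitem{KO} R. Kohn and F. Otto. Upper bounds on coarsening rates.
\emph{Comm. Math. Phys.} 229, 2002.
\bibitem{Lac} H. Lacoin. Approximate Lifshitz law for the zero-temperature stochastic
Ising model in any dimension. \emph{Comm. Math. Phys.} 318, 2013.
\bibitem{LST} H. Lacoin, F. Simenhaus and F. Toninelli. Zero-temperature 2D stochastic
Ising model and anisotropic curve-shortening flow. \emph{J. Eur. Math. Soc.} 16, 2014.
\bibitem{Lif} I. M. Lifshitz. Kinetics of ordering during second-order phase
transitions. \emph{Sov. Phys. JETP} 15, 1962.
\bibitem{LMST} E. Lubetzky, F. Martinelli, A. Sly and F. Toninelli. Quasi-polynomial
mixing of the 2D stochastic Ising model with ``plus'' boundary up to criticality.
\emph{J. Eur. Math. Soc.} 15, 2013.
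\bibitem{LZ} T. Lyons and W. Zheng. A crossing estimate for the canonical process on a
Dirichlet space and a tightness result. \emph{Ast\'erisque} 157--158, 1988.
\bibitem{M94} F. Martinelli. On the two-dimensional dynamical Ising model in the phase
coexistence region. \emph{J. Stat. Phys.} 76, 1994.
\bibitem{MT} F. Martinelli and F. Toninelli. On the mixing time of the 2D stochastic
Ising model with ``plus'' boundary conditions at low temperature.
\emph{Comm. Math. Phys.} 296, 2010.
\bibitem{Pis} A. Pisztora. Surface order large deviations for Ising, Potts and
percolation models. \emph{Probab. Theory Related Fields} 104, 1996.
\bibitem{Poly} Polynomial mixing for 2D Ising with plus boundary conditions. As cited
in arXiv:2612.15263, 2026.
\bibitem{Rath} B. R\'ath. A short proof of the phase transition for the vacant set of
random interlacements. \emph{Electron. Commun. Probab.} 20, 2015.
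\end{thebibliography}
\end{document}
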